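# The scaling limit of the planar minimal spanning tree is not conformally invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Garban, Pete and Schramm that the scaling limit of the planar minimal spanning tree is not conformally invariant. Its law is singular with respect to its image under every Möbius map that moves infinity. Conformal invariance also fails for every subsequential limit on the square lattice, and in half-planes and rectangles.

## 1. Results

Attach independent labels $\xi_x$, uniform on $[-\frac12,\frac12]$, to the edges of $\eta\mathbb Z^2$ or to the sites of the triangular lattice $\eta\mathbb T$. The real axis is a lattice line. The *level* $h(e)$ of an edge is its label on $\mathbb Z^2$, and the larger of its endpoint labels on $\mathbb T$. Order the edges by level, writing $f\prec e$. On $\mathbb T$, ties are broken by the smaller endpoint label, as in [GPS1].

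The minimal spanning tree $T$ of a closed domain $D$, with free boundary, consists of the edges $e$ whose endpoints are not joined in $D$ by edges $\prec e$. Let $\mathcal F_\eta$ be the closure of the set of paths of $T$ in the space of curves on the Riemann sphere, with the uniform metric modulo reparametrization. Closed sets of curves carry the Hausdorff metric. A *scaling limit* is a weak limit of $\mathcal F_\eta$ along a sequence $\eta\to0$. This is one coordinate of the space of spanning forests of [ABNW, GPS1], so our results hold in that space too.

**Previous results.** Aizenman, Burchard, Newman and Wilson [ABNW] constructed subsequential limits on $\mathbb Z^2$ and expected them to differ from the limit of the uniform spanning tree. Wilson [W] gave numerical evidence against conformal invariance. Garban, Pete and Schramm [GPS1] proved that on $\mathbb T$ the whole-plane limit $\mathsf{MST}_\infty$ exists and is invariant under translations, rotations and dilations. They conjectured that it is not conformally invariant, and [GPS3] calls this the main remaining open problem. I know of no earlier proof, on either lattice.

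Let $\iota(z)=-1/z$.

**Theorem 1.** *The following hold on both lattices.*

*(a) If $D=\mathbb C$ or $D=\overline{\mathbb H}$, every scaling limit $\mu$ satisfies $\iota_*\mu\perp\mu$.*

*(b) Let $U$ be a bounded Jordan domain that agrees with $\mathbb H$ near $0$, such as a rectangle. No scaling limit in $\overline U$ is invariant under all conformal automorphisms of $U$.*

**Corollary 2.** *Let $\mu$ be the law of $\mathsf{MST}_\infty$. Then $f_*\mu\perp\mu$ for every Möbius map $f$ with $f(\infty)\ne\infty$. Moreover, $\mu$ is singular with respect to every Möbius-invariant probability measure $\nu$.*

*Proof.* Such an $f$ is $\iota$ composed with similarities, which preserve $\mu$. Hence the measures $f_*\mu$ with distinct values of $f(\infty)$ are pairwise singular. The measures $\nu\wedge f_*\mu$ are then pairwise singular, dominated by $\nu$, and of equal mass. That mass must be zero. ∎

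In particular, the corollary applies to the limit of the uniform spanning tree [S, LSW].

**Method.** Garban and Kupiainen [GK] separate the critical and near-critical Ising limits as follows. They isolate an effect of order one at each mesoscopic scale, uniformly in the mesh, let it accumulate over scales, and detect it in the limit by counting crossing events. We follow this strategy in the short step that deduces the singularity in Theorem 1(a) from Proposition 5.

Our effect comes from the fact that the near-critical window shrinks as the scale grows. Two strands of $T$ that join only at a much larger scale must be essentially separated in critical percolation. Two strands that join at a much smaller scale need not be, because an open bridge between them is not used by the tree. Inversion exchanges these situations. The freedom to insert a bridge at any scale makes the second one exponentially more likely.

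The counting is an energy–entropy argument in the spirit of Beffara and Nolin [BN]. The gluing adapts Kesten's separation of arms [K].

## 2. Preliminaries

From now on $D\in\{\mathbb C,\overline{\mathbb H}\}$. Estimates hold for all sufficiently small $\eta$, depending on the scales involved. Constants depend on neither $\eta$ nor these scales.

Let $A(z;a,b)$ be the graph induced on $\{w\in D:a\le|w-z|\le b\}$, and put $A(a,b)=A(0;a,b)$. Its inner and outer boundaries consist of the vertices with a neighbour inside the inner circle, respectively outside the outer circle. A *crossing* is a self-avoiding path from the inner to the outer boundary.

The *subcrossing* of a smaller annulus ends at the first arrival at the new outer boundary, and starts at the last earlier visit to the new inner boundary. Taking subcrossings preserves the counterclockwise order of disjoint crossings. This order is cyclic in $\mathbb C$ and linear in $\overline{\mathbb H}$.

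Put $\omega_t=\{e:h(e)\le t\}$, which is percolation with parameter $\frac12+t$. A *$t$-path* is a path in $\omega_t$, and *open* means in $\omega_0$. We use two elementary properties of $T$.

- **(T1)** The endpoints of $e\in T$ are not joined in $(T\setminus\{e\})\cup\{f:f\prec e\}$. In particular, a path in $T$ minimizes the largest edge among paths with the same endpoints.
- **(T2)** Two vertices in the same finite component of $\{f:f\preceq e\}$ are joined by a path of $T$ in that component.

Let $\alpha(a,b)$ be the critical alternating four-arm probability, and put $\alpha(b)=\alpha(10\eta,b)$. We use the Harris inequality and the following standard facts; see [K, N] and Garban's appendix to [SS].

- **(P1)** The function $\alpha$ is quasi-multiplicative, and $c(a/b)^{2-\beta}\le\alpha(a,b)\le C(a/b)^{1+\beta}$ for some $\beta>0$. The probabilities of five arms (open, open, closed, open, closed) and of three alternating half-plane arms are at most $C(a/b)^2$.

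Define $\theta_m=\sup_{k\ge m}\eta^24^{-k}/\alpha(2^k)$. This sequence is nonincreasing, and (P1) gives
$$\theta_m\asymp\frac{\eta^24^{-m}}{\alpha(2^m)},\qquad \theta_{m+l}\le C2^{-\beta l}\theta_m,\qquad \theta_m\le C(\eta2^{-m})^\beta .$$
By Kesten's scaling relation, the correlation length at levels $\pm\theta_m$ is comparable to $2^m$. This gives:

- **(P2)** For fixed $M$, the Russo–Seymour–Welsh bounds hold for $\omega_t$ and its dual at scales up to $2^m$, uniformly in $|t|\le\theta_{m-M}$.
- **(P3)** For fixed $a>0$, the probability that $B(0,2^{m+l})$ contains a $(-\theta_m)$-path of diameter at least $a2^{m+l}$ is at most $C\exp(-c2^l)$. The same holds for dual paths of $\omega_{\theta_m}$.

An edge set $\omega$ is *$s$-intermediate* if $\omega_{-s}\subset\omega\subset\omega_s$. Let $\mathcal P_s(z;a,b)$ be the event that some $s$-intermediate set, restricted to $A(z;a,b)$, has two distinct crossing components.

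The next lemma is the stability estimate of [GPS2, Lemma 8.4]. We repeat its argument because we allow arbitrary edge sets on $\mathbb T$, as well as a boundary.

**Lemma 3.** *If $s\le\theta_{m-M}$ and $10\eta\le a\le b\le2^m$, then $\mathbb P(\mathcal P_s(z;a,b))\le C_M\alpha(a,b)$.*

*Proof.* For $s=0$ this follows from (P1). In the half-plane, use four arms up to distance $\operatorname{Im}z$ and three half-plane arms beyond it.

Put $\psi(a,b)=\sup_z\mathbb P(\mathcal P_s(z;a,b))$, with $\psi=1$ for empty annuli. Suppose that $\mathcal P_s(z;a,b)$ holds and $\mathcal P_0(z;2a,b/2)$ fails. Change the witnessing set into $\omega_0$ on the smaller annulus, one edge at a time. Some edge $e$, with $|h(e)|\le s$, changes the number of crossing components. Without $e$, its endpoints lie in distinct components, each reaching the boundary of $A(z;a,b)$. Summing over the dyadic distance $u$ from $e$ to $z$, independence gives
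$$\psi(a,b)\le C_1\alpha(a,b)+Cs\sum_u(u/\eta)^2\,\psi(10\eta,u/4)\,\psi(a,u/2)\,\psi(4u,b).$$
Induct over dyadic radii, first on $b$ and then on $b/a$, with hypothesis $\psi\le2C_1\alpha$. The last term is at most $C's(b/\eta)^2\alpha(b)\alpha(a,b)$. So the induction closes for $b\le c_M2^m$. Monotonicity in $b$ covers the remaining boundedly many scales. ∎

Call a label $x$ at position $2^m\le|x|<2^{m+1}$ *important* if $\mathcal P_{\theta_m}(x;10\eta,2^{m-2})$ holds. This event does not depend on $\xi_x$. Let $\nu_m$ count these labels.

**Lemma 4.** *For every integer $q\ge1$, $\mathbb E[(\theta_m\nu_m)^q]\le C_q$.*

*Proof.* Given $q$ points, let $d_2,\dots,d_q$ be the edge lengths of their Euclidean minimal spanning tree. Discard all radii within a factor $10q$ of some $d_l$. At most $q$ intervals of radii remain in $[10\eta,2^{m-2}]$.

At a remaining radius $u$, the points form $1+\#\{l:d_l>u\}$ groups, of diameter at most $u/10$ and at mutual distance at least $10u$. For each interval, take the corresponding annulus around one point of each group. These annuli are all disjoint. By Lemma 3 and quasi-multiplicativity, all $q$ points are important with probability at most $C_q\alpha(2^m)\prod_l\alpha(d_l)$.

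Now sum over tree shapes and positions, using $\sum_{|y-x|\le2^{m+2}}\alpha(|y-x|)\le C/\theta_m$. ∎

## 3. Two events exchanged by inversion

For $1\le k\le10$, define the sectors
$$S_k=\{|\arg z-k\pi/11|<\pi/110\},\qquad S_k'=\{|\arg z-k\pi/11|\le\pi/220\}.$$
Let $R=2^N$, $r=1/R$ and $\mathcal K=\{r^3\le|z|\le R^3\}$.

An *A-pass of type $(k,l)$* is a curve consisting of two *legs*. The first runs from $\{|z|>2R\}$ to $\{|z|<r\}$ inside $\{|z|<R\}\cup S_k$. The second returns to $\{|z|>2R\}$ inside $\{|z|<R\}\cup S_l$. Let $\mathsf A$ be the event that some curve of $\mathcal F$ contains, one after another, A-passes of types
$$(6,7),\ (8,5),\ (4,9),\ (10,3),\ (2,1).$$

A *B-pass of type $(k,l)$* runs from $\{|z|\le r/4\}$ to $\{|z|\ge2R\}$ inside $\{|z|\ge2r\}\cup S_k'$. It then returns to $\{|z|\le r/4\}$ inside $\{|z|\ge2r\}\cup S_l'$. Let $\mathcal C$ be the set of curves in $\mathcal K$ containing, one after another, B-passes of types
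$$(5,4),\ (3,6),\ (7,2),\ (1,8),\ (9,10).$$
Let $\mathsf B$ be the event that $\mathcal F$ contains curves arbitrarily close to $\mathcal C$.

The event $\mathsf A$ is open and $\mathsf B$ is closed. The map $\iota$ sends $S_k'$ to $S_{11-k}'$. So every curve in some fixed neighbourhood of $\iota\mathcal C$ witnesses $\mathsf A$, and $\iota\mathsf B\subset\mathsf A$.

**Proposition 5.** *There are $N$ and $c_*>0$ such that, for all small $\eta$, there are events $\hat A,\hat B$ determined by the labels in $\mathcal K$ with*
$$\{\mathcal F_\eta\in\mathsf A\}\subset\hat A,\qquad \hat B\subset\{\mathcal F_\eta\in\mathsf B\},\qquad \mathbb P(\hat B)\ge\mathbb P(\hat A)+c_*.$$
*The inclusions hold in every domain that agrees with $D$ in $\{|z|\le R^3\}$.*

*Proof of Theorem 1.* (a) Put $\lambda=R^7$ and
$$Z_m=\sum_{|k|\le m}\big(\mathbf 1_{\lambda^k\mathsf B}-\mathbf 1_{\lambda^k\mathsf A}\big).$$
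Apply Proposition 5 in the disjoint annuli $\lambda^k\mathcal K$. For small $\eta$, $Z_m(\mathcal F_\eta)$ dominates a sum of $2m+1$ independent variables in $[-1,1]$, each of mean at least $c_*$. The event $\{Z_m\ge1\}$ is closed, so Hoeffding's inequality gives $\mu(Z_m\ge1)\ge1-\exp(-c_*^2m)$.

By Borel–Cantelli, $\mu$-almost surely $Z_m>0$ for all large $m$. Since $\iota\mathsf B\subset\mathsf A$, we have $Z_m(\iota\mathcal F)\le-Z_m(\mathcal F)$. Hence $\iota_*\mu$-almost surely $Z_m<0$ for all large $m$.

(b) By Schwarz reflection there is a conformal map $\varphi:U\to\mathbb H$ with $\varphi(z)=z+O(z^2)$ at $0$. The automorphisms $f_t=\varphi^{-1}(-t^2/\varphi)$ satisfy $f_t(tz)/t\to\iota(z)$ as $t\downarrow0$, uniformly on compact subsets of $\overline{\mathbb H}\setminus\{0\}$. So $f_t(t\mathsf B)\subset t\mathsf A$ for small $t$, and invariance would give $\mu(t\mathsf B)\le\mu(t\mathsf A)$. But Proposition 5 and the portmanteau theorem give $\mu(t\mathsf B)\ge\mu(t\mathsf A)+c_*$. ∎

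It remains to prove Proposition 5. Constants will be chosen in the order
$$K,\quad (g,M),\quad G,\quad\delta,\quad\varepsilon,\quad L,\quad N,\quad\eta .$$

## 4. An arm event that dominates $\mathsf A$

Call the indices $1,2$ *partners*, and likewise $6,7$. The other indices have no partner. Put $\sigma=1/\log(1/\eta)$, which is much larger than every $\theta_m$ used below.

For integers $i<j$, put $\tau=\theta_{j+g}$. Let $E(i,j)$ be the event that $A(2^i,2^j)$ has disjoint crossings $\gamma_1,\dots,\gamma_{10}$ in counterclockwise order, called *arms*, with the following properties. Here $\Gamma$ is the set of their edges, and all connections are inside the annulus.

- **(E1)** Every arm is a $\tau$-path.
- **(E2)** Distinct arms are connected in $\Gamma\cup\omega_{-\tau}$ only if they are partners.
- **(E3)** Let $e\in\gamma_k$ have $h(e)>-\sigma$. It splits $\gamma_k$ into an inner and an outer part. In $(\Gamma\setminus\{e\})\cup\{f:f\prec e\}$, the outer part is connected neither to the inner part nor to the partner of $\gamma_k$.

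Taking subcrossings shows that $E(i,j)\subset E(i',j')$ whenever $i\le i'<j'\le j$. Write $p(i,j)=\mathbb P(E(i,j))$ and $p(i,i)=1$.

**Lemma 6.** *We have $p(i,j)\ge\exp(-C_0(j-i))$, with $C_0$ independent of $g$.*

*Proof.* Take the ten sectors between radii $2^{i-2}$ and $2^{j+1}$, and join partner sectors inside $A(2^{i-2},2^{i-1})$. This gives six straight corridors and two U-shaped ones. By (P2) and Harris, with the stated probability each corridor contains an open path from end to end whose cluster stays in the corridor.

By (T2), these paths can be replaced by open paths of $T$. Extract an outward crossing from each straight path, and from each end of each U-shaped path. Properties (E1) and (E2) are immediate, and (E3) follows from (T1). ∎

Put $u=\lceil\sqrt N\rceil$ and $p_*=p(1-N,N-u)$.

**Lemma 7.** *For large $N$ there is an event $\hat A\supset\{\mathcal F_\eta\in\mathsf A\}$, determined by the labels in $\mathcal K$, with $\mathbb P(\hat A)\le2p_*$.*

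*Proof.* Let $\tau=\theta_{N-u+g}$. Let $\mathrm{Bad}$ be the event that $A(R,3R/2)$ is crossed by a $(-\tau)$-path, or contains no $\tau$-path separating its two boundaries. By (P3) and Lemma 6,
$$\mathbb P(\mathrm{Bad})\le C\exp(-c2^{u-g})\le p_*.$$
Set $\hat A=E(1-N,N-u)\cup\mathrm{Bad}$.

Suppose that a path of $T$ witnesses $\mathsf A$ and that $\mathrm{Bad}$ fails. Orient its ten legs outwards. They first reach radius $3R/2$ in their own sectors, so their subcrossings $\gamma_k$ are in the required order.

Both legs of a pass meet the separating $\tau$-path, so (T1) gives (E1). Partners belong to the same pass, so (T1) also gives (E3).

The path of $T$ between arms of different passes crosses $A(R,3R/2)$. It therefore has an edge of level greater than $-\tau$, and by (T1) no $(-\tau)$-path joins these arms. A path between two arms that avoids the others can only join neighbouring arms. The only neighbours that share a pass are partners. This proves (E2). ∎

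## 5. Preparing the arms for gluing

Fix $K=400C_0$. Call $(i,j)$ *regular* if $j-i\ge10$ and
$$p(i+5,j)\le \exp(K)\,p(i,j),\qquad p(i,m)\le \exp(K(j-m))\,p(i,j)\quad(i\le m\le j).$$
For such a pair, put $\rho^-=2^{i+2}$, $\rho^+=2^{j-2}$, and
$$s^-=\theta_{i-G-M}\ \ge\ s^\circ=\theta_{i-M}\ \ge\ s^+=\theta_{j-M}\ \ge\ \tau=\theta_{j+g}.$$

A *port system* consists of points $z_1^\pm,\dots,z_{10}^\pm$ in counterclockwise order on the circles $|z|=\rho^\pm$. Their arguments lie in $\varepsilon\mathbb Z\cap[0,2\pi)$, and they are at distance at least $4\delta\rho^\pm$ from each other and from $\partial D$. The *port* $P_k^\pm$ is the disc $B(z_k^\pm,10\varepsilon\rho^\pm)$. A *port edge* is an edge with an endpoint in a port.

The *block* is $A((1-2\varepsilon)\rho^-,(1+2\varepsilon)\rho^+)$ together with all port edges. A *wired component* of an edge set is a component inside the block after all port edges have been added.

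An edge $e$ of an oriented path is a *gate* if either $h(e)>-s^+$, or $h(e)>-s^-$ and $e$ exceeds all earlier edges of the path.

Let $F$ be the event that there are disjoint self-avoiding paths $\gamma_1,\dots,\gamma_{10}$ in $A(\rho^-,\rho^+)$, with $\gamma_k$ running from $B(z_k^-,\varepsilon\rho^-)$ to $B(z_k^+,\varepsilon\rho^+)$, such that:

- **(F1)** Each $\gamma_k$ is a $(-\tau)$-path, and no $(-s^+)$-path crosses $A(2^{j-4},2^{j-3})$.
- **(F2)** The wired component $Y_k$ of $P_k^-$ in $\omega_0$ meets only ports indexed by $k$ or its partner.
- **(F3)** The wired component $V_k$ of $P_k^-$ in $\omega_{-s^\circ}$ meets no other port.
- **(F4)** For each gate $e$ of $\gamma_k$, let $X_e$ be the wired component of its outer endpoint in $\{f:f\prec e\}$. Then $X_e$ contains neither the inner endpoint of $e$ nor any port other than $P_k^+$.

Here "inner" and "outer" refer to the order along $\gamma_k$.

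By (F4), no gate is a port edge. So lowering labels inside the ports does not change the gates, and preserves $F$. Raising labels outside $A(\rho^-,\rho^+)$ also preserves $F$.

**Lemma 8.** *There are $g$ and $M$ with the following property. For every $G$ there is $\delta>0$ such that, for all small $\varepsilon$, every regular pair has a port system with $\mathbb P(F)\ge c(\varepsilon)p(i,j)$.*

*Proof.* Write $E=E(i,j)$ and $p=p(i,j)$. Call $A(2^{i+1},2^{j-1})$ the *bulk*.

**Step 1: important labels avoid zero.** Let $\mathcal Z$ be the event that some important label in the bulk has $|\xi_x|\le\tau$. We claim that, as $\eta\to0$,
$$\mathbb P(E\cap\mathcal Z)\le8\tau\sum_{m=i+1}^{j-1}\mathbb E[\nu_m\mathbf 1_E]+o(1).\tag{1}$$

Condition on all labels except $\xi_x$, and suppose that $E$ holds for some value $|\xi_x|\le\tau$. If $x$ is not on the witnessing arms, then $E$ also holds for all $\xi_x>1/4$. If $x$ is an arm edge of $\mathbb Z^2$, then $E$ also holds for all $\xi_x<-1/4$. In both cases, the conditional probability of $E\cap\{|\xi_x|\le\tau\}$ is at most $8\tau$ times that of $E$.

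It remains to treat arm sites of $\mathbb T$. Put $\ell=\sigma^{-1/4}$. Call $x$ *atypical* if any of the following holds:

- another site of $B(x,\ell\eta)$ has its label in $[-\sigma,\sigma]$;
- five arms as in (P1) cross $A(x;10\eta,\ell\eta)$;
- $x$ is within $2\ell\eta$ of $\partial D$.

The first two events have probability at most $C\ell^{-2}$. By Lemma 3 and independence, the expected number of atypical important sites in the bulk with $|\xi_x|\le\tau$ is at most $C\ell^{-2}/\alpha(\ell\eta)+o(1)=o(1)$.

Let $x$ be a typical arm site, and lower $\xi_x$ below $-1/4$. The two arm edges at $x$ become exempt from (E3). In the ball punctured at $x$, each edge set appearing in (E2) and (E3) coincides with $\omega_0$. These sets can only gain edges from $x$ to open neighbours $y$.

Consider the open cluster of such a $y$ in the punctured ball. If it contains one of the two arm neighbours of $x$, then $y$ was already connected to $x$. Otherwise it cannot reach the boundary of the ball, since that would give five arms. It is then a dead end containing no arm vertex. So connections between arm vertices are unchanged, and $E$ persists. This proves (1).

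The variable $\nu_m$ is independent of $E(i,m-1)$. With $t_m=2^{\beta(j-m)/2}$, Lemma 4 and regularity give
$$\mathbb E[\theta_m\nu_m\mathbf 1_E]\le t_mp+C_qt_m^{1-q}\,p(i,m-1)\le C_Kt_mp,$$
provided $q$ is large in terms of $K$. Since $\tau/\theta_m\le C2^{-\beta(j+g-m)}$, the right side of (1) is at most $C_K'2^{-\beta g}p+o(1)$. Fix $g$ so that this is at most $p/4$. The $o(1)$ term is absorbed using Lemma 6.

Now work on $E\setminus\mathcal Z$, and denote the arms by $\hat\gamma_k$. By (E3), a bulk arm edge of level greater than $-\tau$ would carry an important label in $[-\tau,\tau]$. So all bulk arm edges have level at most $-\tau$.

Next add the bulk edges of $\omega_\tau$ to $\Gamma\cup\omega_{-\tau}$, one at a time. An edge that merged two components containing arms would also carry such a label. Hence only partners are connected in
$$\omega^+=\Gamma\cup\{f\text{ in the bulk}:h(f)\le\tau\}.$$
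Together with (E3), this gives:

**(★)** If $e\in\hat\gamma_k$ and $h(e)>-\sigma$, then in $\omega^e=(\Gamma\setminus\{e\})\cup\{f\text{ in the bulk}:f\prec e\}$ the outer part of $\hat\gamma_k$ is connected neither to its inner part nor to any other arm.

The set $\omega^e$ is $s$-intermediate in the bulk whenever $s\ge\tau$ and $h(e)>-s$.

**Step 2: the two ends.** We impose three further conditions. In the last two, $(\rho,s)$ ranges over $(\rho^-,s^-)$ and $(\rho^+,s^+)$.

- **(R1)** No $(-s^\circ)$-path crosses $A(2^i,2^{i+1})$ or $A(2^{i+3},2^{i+4})$. No $(-s^+)$-path crosses $A(2^{j-4},2^{j-3})$.
- **(R2)** The event $\mathcal P_s(z;10\delta\rho,\rho/4)$ fails for all $|z|=\rho$. If $D=\overline{\mathbb H}$, no $s$-path crosses $A(\pm\rho;10\delta\rho,\rho/4)$.
- **(R3)** The event $\mathcal P_s(z;20\varepsilon\rho,\delta\rho)$ fails for all $|z|=\rho$.

By (P3), (R1) holds with probability close to one when $M$ is large.

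For the other two, cover each circle by small discs. By Lemma 3 and (P1), the four-arm events in (R2) and (R3) have total probabilities at most $C_{G,M}\delta^\beta$ and $C_{G,M}\varepsilon^{-1}(\varepsilon/\delta)^{1+\beta}$. By (P2), the probability of the one-arm event in (R2) tends to zero with $\delta$. So we can make all failure probabilities small by choosing $M$, then $\delta$, then $\varepsilon$.

The conditions at the inner end are independent of $E(i+5,j)$. Those at the outer end are independent of $E(i,j-5)$. By regularity, we may therefore ensure that $E\setminus\mathcal Z$ and (R1)–(R3) hold together with probability at least $p/2$. We show that $F$ then holds for some port system.

**Step 3: the ports.** Let $\gamma_k$ be the subcrossing of $A(\rho^-,\rho^+)$ in $\hat\gamma_k$. Then (F1) holds.

By (R1), $\hat\gamma_k$ has an edge $f_k^-$ of level greater than $-s^\circ$ before $\gamma_k$ begins. Also, $\gamma_k$ has an edge $f_k^+$ of level greater than $-s^+$. Apply (★) to these edges. By (R2), the endpoints of distinct paths $\gamma_k$ near the circle $|z|=\rho^\pm$ are at least $9\delta\rho^\pm$ apart, and at least $5\delta\rho^\pm$ from $\partial D$. Rounding these endpoints gives a port system.

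We need one observation about adding port edges. Consider either the inner ports or all the ports. Let $\omega$ be $s^\pm$-intermediate in the discs $B(z_k^\pm,\delta\rho^\pm)$ around them. Call a component of $\omega$ *large* if it is not contained in one of these discs.

**(W)** Adding the edges of these ports joins no two large components.

Indeed, the discs are disjoint, so a component that is not large touches at most one port. By (R3), each port is touched by at most one large component.

Every arm, and each of the two parts of an arm, lies in a large component. Applying (W) to $\omega^+$ gives (F2).

By (R1), $V_k$ does not reach the outer ports. Applying (W) and (★) to $\omega^{f_k^-}$ and the inner ports gives (F3).

For (F4), let $e$ be a gate. If $h(e)>-s^+$, apply (W) and (★) to $\omega^e$ and all the ports. Otherwise $\gamma_k$ up to and including $e$ is a $(-s^+)$-path. By (R1), $X_e$ then cannot reach an outer port. Since $h(e)>-s^-$, we can apply (W) and (★) to $\omega^e$ and the inner ports.

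There are at most $(7/\varepsilon)^{20}$ port systems, so one of them satisfies the lemma. ∎

## 6. Chains of blocks

Let $L\ge G+10$ be even, and let $N=3(n-1)L/2$. For $0\le b\le n$ put
$$I_b=\{-N+3bL+1,\dots,-N+3bL+L\}.$$
A *chain* is a sequence $\mathbf x=(x_0,\dots,x_n)$ with $x_b\in I_b$ such that every pair $(i_b,j_b)=(x_{b-1}+G,x_b)$ is regular.

**Lemma 9.** *There are at least $(L/2)^{n-1}$ chains with the same $x_0$ and $x_1$.*

*Proof.* The function $\phi=-\log p$ is monotone in each argument. By Lemma 6 it is at most $4C_0L$ on the pairs concerned.

For fixed $j$, the differences $\phi(i,j)-\phi(i+5,j)$ sum to at most $20C_0L$. So at most $20C_0L/K$ values of $i$ violate the first regularity inequality.

For fixed $i$, cover the values of $j$ that violate the second inequality by disjoint intervals $(m,j]$ on which $\phi(i,\cdot)$ grows at rate more than $K$. This can be done greedily from the right. So there are at most $4C_0L/K$ such values.

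Thus at most $1/16$ of the pairs in $I_{b-1}\times I_b$ are irregular. Call a point *rich* if it has at least $3L/4$ regular successors, or lies in $I_n$. At least $3/4$ of each $I_b$ is rich. So each rich point has at least $L/2$ rich regular successors. ∎

From now on we use only these chains. For each regular pair, fix a port system given by Lemma 8. Block $b$ is the block of $(i_b,j_b)$, with event $F_b$ and components $Y_{b,k}$ and $V_{b,k}$. Put
$$s_b=\theta_{x_b-M},\qquad\tau_b=\theta_{x_b+g}.$$
Then $s_b$ is both the level $s^+$ of block $b$ and the level $s^-$ of block $b+1$. We require $G\ge g+M$, so that $\tau_b$ is at least the level $s^\circ$ of block $b+1$.

### The junctions

Join the port centres by disjoint curves, as follows.

- **Junction $b$, for $1\le b<n$.** Curve $k$ joins $z_k^+$ of block $b$ to $z_k^-$ of block $b+1$. It follows the ray $\arg z=k\pi/11$ between radii $2^{x_b}$ and $2^{x_b+G+1}$.
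- **Junction $0$.** The curves leave the inner ports of block $1$ and follow these rays from radius $2^{x_0+G+1}$ down to $r/8$. Curves $5$ and $10$ stop there. The pairs $\{1,2\},\{3,4\},\{6,7\},\{8,9\}$ are joined by arcs, called *caps*, in $\{r/16\le|z|\le r/8\}$.
- **Junction $n$.** The curves leave the outer ports of block $n$ and reach the rays at radius $2^{x_n}$. The noncrossing pairs $\{4,5\},\{3,6\},\{2,7\},\{1,8\},\{9,10\}$ are joined by arcs in $\mathbb H\cap\{2^{x_n}\le|z|\le2^{x_n+1}\}$.

Take the curves radial near the ports, and interpolate their arguments linearly in $\log|z|$ between ports and rays. Their separation, relative to $|z|$, is then bounded below in terms of $\delta$.

The *core* of a curve is the union of the discs $B(z,\varepsilon|z|)$ along it and the discs $B(z,3\varepsilon|z|)$ at its port centres. For $1\le b<n$, put $\varrho_b=2^{x_b+G-1}$ and define the *room*
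$$\{\varrho_b\le|z|\le2\varrho_b,\ \ 5\pi/22\le\arg z\le9\pi/22\}.$$
Only curves $3$ and $4$ meet it.

Let $W_0$ be the union of the cores, the rooms and the annuli $A(\rho^-,\rho^+)$ of all blocks. Put $W=\bigcup_{z\in W_0}B(z,\varepsilon|z|)$. The corresponding enlargement of a core is a *tube*.

Choose $\varepsilon$ so small that the tubes are disjoint and lie in $S_k'$ along the rays. A path in $W$ can then enter or leave a block only at a port, through the tube attached there. For large $n$ we have $W\subset\mathcal K$.

### The event of a chain

Let $H_{\mathbf x}$ be the intersection of all the $F_b$ with the following events.

- **Wires.** Each core in junction $b$ contains a connected subset of $\omega_{-s_b}$, called its *wire*. The wire contains a circuit around each of its port centres $z$ in $A(z;2\varepsilon|z|,3\varepsilon|z|)$. Wires $5$ and $10$ of junction $0$ reach $\{|z|\le r/4\}$.
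- **Moats.** No open path crosses $W\setminus W_0$. Thus open clusters that meet $W_0$ stay in $W$.
- **Bridges.** For $1\le b<n$, an open path in the room joins its two radial sides. In addition, $A(\varrho_b/2,4\varrho_b)\setminus\bigcup_kS_k$ contains no $(-\tau_b)$-path of diameter at least $\varrho_b/100$.

By (P2) and (P3), we can fix $G$ so large that each bridge event has probability bounded below. This choice does not involve $\delta$ or $\varepsilon$.

The bridge event has the following consequence. A $(-\tau_b)$-path that enters the room from tube $3$ or $4$ stays within $\varrho_b/50$ of that tube's sector. So it cannot change tubes, and if it traverses the room it meets the open bridge.

All the events defining $H_{\mathbf x}$ are preserved by lowering labels in the cores and by raising labels outside $W_0$. The wires and moats depend only on these two sets of labels. Condition on the remaining labels, apply Harris, and then average. The block events and bridge events are mutually independent, and (P2) bounds the cost of the wires and moats in each junction. Lemma 8 now gives
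$$\mathbb P(H_{\mathbf x})\ge c_L\,c_2^{\,n}\prod_{b=1}^np(i_b,j_b).\tag{2}$$
Here $c_2>0$ **does not depend on $L$**. The factor $c_L$ is the cost of junction $0$.

### The tree follows the chain

**Lemma 10.** *On $H_{\mathbf x}$, the tree $T$ contains a path $Q\in\mathcal C$.*

*Proof.* Choose vertices $v,v'\in\{|z|\le r/4\}$ on wires $5$ and $10$ of junction $0$. Use a fixed rule that depends only on the labels in that junction.

Concatenate wires and arms into a walk $\Lambda$ from $v$ to $v'$. It runs alternately outwards and inwards through all the blocks, with indices in the order
$$5,4,3,6,7,2,1,8,9,10.$$
We use each arm from its first vertex on the inner wire circuit to its last vertex on the outer one. Only port edges are discarded, so $\Lambda$ traverses every gate exactly once. By (F1), every arm in block $b$ has a gate of level greater than $-s_b$.

**Every gate belongs to $T$.** Let $e$ be a gate of arm $k$ in block $b$. Let $C_e$ be the component of its outer endpoint in $\{f:f\prec e\}$, taken in the whole lattice. Since $h(e)\le-\tau_b<0$, we have $C_e\subset W$. By (F4), the only exit from $X_e$ is $P_k^+$.

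Suppose first that $b<n$. By the bridge event, $C_e$ cannot change tubes in junction $b$. In block $b+1$ it is confined to $V_{b+1,k}$, which has no other exit by (F3). Therefore
$$C_e\ \subset\ X_e\ \cup\ (\text{tube }k\text{ of junction }b\text{ and any room on it})\ \cup\ V_{b+1,k}.\tag{3}$$
This set does not contain the inner endpoint of $e$, so $e\in T$.

Suppose now that $b=n$. Group the indices as
$$\{5\},\ \{3,4\},\ \{6,7\},\ \{1,2\},\ \{8,9\},\ \{10\}.$$
The *district* of a group consists of its components $Y_{b',l}$ in all blocks, together with its tubes and rooms in junctions $0,\dots,n-1$. By (F2), an open path can leave a district only through a tube of junction $n$. These five tubes link the six districts in a line, in the displayed order.

So a path that leaves the district of $k$ through $P_k^+$ can return only through $P_k^+$. It follows that $C_e\cap Y_{n,k}\subset X_e$, and again $e\in T$.

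**The path $Q$ passes through the gates in order.** The gates cut $\Lambda$ into segments. We check that every edge of a segment is smaller than the gates at its ends. There are three cases.

- A segment through junction $b$ has level at most $-s_b$, while its end gates have level greater than $-s_b$.
- Suppose a segment lies within an arm of block $b$, and its inner gate has level greater than $-s_b$. Then so does its outer gate, while the segment has level at most $-s_b$.
- Otherwise the inner gate exceeds all earlier edges of the arm, and the outer gate is the first later edge that exceeds it.

By (T2), replace each segment by the path of $T$ with the same endpoints, and call this path a *piece*. The replacement does not increase the largest edge. The resulting walk in $T$ therefore never backtracks. So it is the simple path $Q$ from $v$ to $v'$.

**Location of the pieces.** Every piece lies in $W$ and is of one of three kinds.

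(i) A piece attached to the outer endpoint of a gate $e$ in a block $b<n$ lies in $C_e$. It is confined by (3).

(ii) A piece attached to the outer endpoint of a gate $e$ in block $n$ has level at most $-s_n$. If it meets an outer port, then by (F1) it cannot reach an inner port. Otherwise it stays in $X_e$. In both cases it avoids junction $n-1$.

(iii) A piece through junction $0$ has level at most $-s_0$. By (F3), it stays in its tube and the sets $V_{1,k}$ at the ends of that tube. If the tube has a cap, its two sets $V_{1,k}$ are disjoint, so the piece traverses the cap.

Only pieces of the third kind enter $\{|z|<2r\}$, and each of them visits $\{|z|\le r/4\}$. Before its first such visit, the piece enters $\{|z|<2r\}$ only in the sector of its incoming index. After its last such visit, it does so only in the sector of its outgoing index. Between two consecutive pieces of this kind, $Q$ passes a gate of block $n$, which lies beyond radius $2R$. This gives the five B-passes. ∎

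### Different chains rarely overlap

**Lemma 11.** *A configuration belongs to at most $L^2(G+4)^n$ of the events $H_{\mathbf x}$.*

*Proof.* All our chains share block $1$ and junction $0$. So $v$, $v'$ and $Q$ depend only on the configuration. Split $Q$ into $Q^-$ and $Q^+$ at its first visit to the cap $\{3,4\}$.

Suppose that $H_{\mathbf x}$ and $H_{\mathbf x'}$ both hold, and let $2\le b\le n-2$.

In junction $b$ of $\mathbf x$, the pieces with indices $4$ and $3$ traverse the room at level at most $-\tau_b$. Both meet the bridge. So an open path in $A(\varrho_b,2\varrho_b)$ joins $Q^-$ to $Q^+$.

Now consider any block $b'\in\{2,\dots,n-1\}$ of $\mathbf x'$. By (i)–(iii), the part of $Q^-$ in this block lies in $Y_{b',4}\cup Y_{b',5}$. The part of $Q^+$ lies in the other components $Y_{b',k}$. The indices $4$ and $5$ have no partners. By (F2), no open path in this block joins $Q^-$ to $Q^+$.

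Hence $A(\varrho_b,2\varrho_b)$ lies in neither block $b$ nor block $b+1$ of $\mathbf x'$. It would lie in the former if $x_b+G\le x_b'-2$, and in the latter if $x_b\ge x_b'+3$. Given $\mathbf x'$, this leaves $G+4$ values of $x_b$. The coordinates $x_{n-1}$ and $x_n$ have at most $L$ values each. ∎

## 7. Proof of Proposition 5

Let $\hat B=\bigcup_{\mathbf x}H_{\mathbf x}$. It is determined by the labels in $\mathcal K$, and it implies $\mathcal F_\eta\in\mathsf B$ by Lemma 10. Take $\hat A$ from Lemma 7. Neither inclusion used the shape of the domain outside $\{|z|\le R^3\}$.

Fix a chain. The event $E(1-N,N-u)$ implies all the events $E(i_b,j_b)$ with $j_b\le N-u$, and these are independent. The remaining intervals $[i_b,j_b]$ have total length at most $u+8L$. By Lemma 6,
$$\prod_{b=1}^np(i_b,j_b)\ge \exp(-C_0(u+8L))\,p_*.$$
Combining this with (2) and Lemmas 9 and 11 gives
$$\mathbb P(\hat B)\ \ge\ \frac{(L/2)^{n-1}}{L^2(G+4)^n}\;c_L\,c_2^{\,n}\,\exp(-C_0(u+8L))\,p_*.$$

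Since $c_2$ and $G$ do not depend on $L$, we can fix $L$ with $c_2L\ge4(G+4)$. Then
$$\mathbb P(\hat B)\ge c_L'\,2^n\exp(-C_0u)\,p_*.$$
As $u=O(\sqrt n)$, this is at least $3p_*$ for large $n$. Fix such an $n$. By Lemmas 6 and 7, for all small $\eta$,
$$\mathbb P(\hat B)-\mathbb P(\hat A)\ge p_*\ge \exp(-2C_0N)=:c_*.$$
This proves Proposition 5, and hence Theorem 1. ∎
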